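# Kinetic limit and photocurrent for Bloch electrons with Weyl nodes and impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we derive the linear Boltzmann equation for Bloch electrons from the Schrödinger equation with a periodic potential, weak static impurities and light of finite coherence time. The limit holds in dimensions two and three and for all kinetic times. All bands are included, with no restriction on their crossings or van Hove singularities. The one condition imposed on the periodic potential holds for all but countably many values of its coupling constant. For a Weyl semimetal with impurities, we deduce that the circular photocurrent is injected at the quantized rate and then saturates at a value set by the mean free path. The main innovation is a way to control the evolution up to any kinetic time using only unitarity and a fourth moment estimate in the trace per unit volume.

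**Key words.** Bloch electrons, Weyl nodes, random Schrödinger equation, Boltzmann equation.

**AMS subject classifications.** 81Q20, 82C70, 82B44.

## 1. Introduction

In this paper, we study independent electrons in a crystal that contains impurities and is exposed to light. Solid-state physics describes such electrons by a Boltzmann equation for the occupation of the Bloch states. Our aim is to derive that equation from the Schrödinger equation, for band structures with Weyl nodes or any other crossings, and to compute the photocurrent from it.

Weyl nodes are conical crossings of two bands in three dimensions. De Juan, Grushin, Morimoto and Moore [13] predicted that circularly polarized light injects current at a rate fixed by the total charge of the optically active nodes. This is the quantized circular photogalvanic effect (CPGE). Motivated by it, Lu, Yang and Zhou [21] expanded the current of a perfect crystal in a slowly varying field and isolated the contribution of the nodes; see also [8] for constant fields. They named disorder as an open direction. Scattering is what turns the injected current into a steady one. In the physics literature it is included through a relaxation time or a kinetic equation [13, 20], and finite disorder is found to spoil exact quantization [28].

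We consider the semiclassical Schrödinger equation
$$
i\varepsilon\partial_t\psi=\Big(-\frac{\varepsilon^2}{2}\Delta+V\big(\tfrac x\varepsilon\big)+\sqrt\varepsilon\,W\big(\tfrac x\varepsilon\big)-\frac1{\sqrt\varepsilon}E\big(\tfrac t\varepsilon\big)\cdot x\Big)\psi,\qquad x\in\mathbb R^d. \tag{1.1}
$$
Here $V$ is periodic, $W$ is a time-independent random potential, and $E$ is the electric field of the light. In this scaling, collisions and photon absorption both occur at rates of order one.

Without light and with $V=0$, the Boltzmann limit was proved by Spohn [25] for short times and by Erdős and Yau [16] for all times. It is also known for the Anderson model [10, 11], for harmonic lattices [23], and for potentials that are random in time [3]. For the continuous and discrete Laplacians, diffusive times have been reached [15, 7]. The proofs for static disorder treat a single dispersion relation and rely on quantitative dispersive or crossing estimates for it. Such estimates are not available for the bands of a general crystal. For $V\neq0$, the Boltzmann equation was derived formally by Bal, Fannjiang, Papanicolaou and Ryzhik [2], and formally with band crossings by Qi, Wang and Watson [24]. To our knowledge there has been no proof, even for an isolated band and without light.

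The main innovation of this paper is to measure errors in the trace per unit volume. The resulting norms are invariant under unitaries on both sides, so errors made on different time intervals simply add. A fourth moment bound then controls the propagator up to any kinetic time, uniformly in $\varepsilon$. What remains is a qualitative limit for expressions of fixed degree. For this limit it is enough that the energy surfaces have no flat pieces, which we show is automatic.

Several ingredients have predecessors. The subdivision of time is the noncommutative sewing lemma [17]. Rough paths were used in free probability in [9], and for a weak deterministic periodic potential in [18]. Bounds on the Dyson series were deduced from its first term in [6]. The Fock space structure of the limit is familiar from [1], and the role of flat pieces was identified in [22].

Our result can be summarized as follows. The averaged density matrix of (1.1) converges to the solution of
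$$
\partial_tf+\nabla_p\lambda_n\cdot\nabla_xf=Q_{\rm imp}f+Q_{\rm opt}f, \tag{1.2}
$$
where both collision operators are given by Fermi's golden rule. The current converges as well. To second order in the field, its circular part is the time integral of a tensor $\beta(t,\omega)$. If the Weyl nodes at the Fermi level have total charge $C_W$, then
$$
\operatorname{tr}\beta(t,\omega)=\frac{C_W}{4\pi}+O(\omega^2+t),
$$
and $\beta$ decays exponentially in $t$ when the collisions connect each energy surface.

The paper is organized as follows. Section 2 introduces the model. Section 3 collects the facts on Weyl nodes and energy surfaces. Section 4 states the main results. Section 5 treats the impurities. Section 6 adds the light and completes the proofs.

## 2. Preliminaries

Let $d\in\{2,3\}$ and $0<\varepsilon\le1$. In the variables $z=x/\varepsilon$ and $s=t/\varepsilon$, equation (1.1) reads
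$$
i\partial_s\psi=\big(H-\sqrt\varepsilon E(s)\cdot z\big)\psi,\qquad H=H^0+\sqrt\varepsilon W,\qquad H^0=-\tfrac12\Delta+V. \tag{2.1}
$$
The potential $V$ is real, smooth and periodic with respect to a lattice $\mathbb L$, whose unit cell $\Gamma$ has volume one. The impurity potential is
$$
W=\sum_{y\in\mathbb L}g_yw_y,\qquad w_y=w(\cdot-y),\qquad w\in C_c^\infty(\mathbb R^d;\mathbb R).
$$
The $g_y$ are real, bounded, independent and identically distributed, with mean zero and variance one. We write $\mathbb E$ for their expectation.

The light is a train of pulses of a fixed, arbitrary length $\ell$:
$$
E(s)=\sum_{j\ge0}\zeta_jF(s-j\ell),\qquad F=a'',\qquad a\in C_c^\infty((0,\ell);\mathbb R^d).
$$
The $\zeta_j$ are independent uniform signs, independent of the impurities, with expectation $\mathbb E_\zeta$. Thus $\ell$ is the coherence time. The case $F=0$ is allowed. We put $\hat F(\omega)=\int F(s)e^{i\omega s}ds$.

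### 2.1. Bloch decomposition

Let $\lambda_1(p)\le\lambda_2(p)\le\cdots$ be the eigenvalues of $H^0(p)=\frac12(-i\nabla+p)^2+V$ on periodic functions, with eigenfunctions $\Psi_n(\cdot,p)$ normalized in $L^2(\Gamma)$. We write $\lambda_{mn}=\lambda_m-\lambda_n$.

Bloch states are labelled by $\alpha=(n,p)\in\mathcal B=\mathbb N\times\Gamma^*$, where $\Gamma^*=\mathbb R^d/\mathbb L^*$, with the measure $d\alpha=\sum_ndp/(2\pi)^d$. We set
$$
\lambda(\alpha)=\lambda_n(p),\qquad v(\alpha)=\nabla\lambda_n(p),\qquad \phi_\alpha(z)=e^{ip\cdot z}\Psi_n(z,p).
$$
A function $b$ on $\mathcal B$ is identified with the *diagonal* operator $\int b(\alpha)|\phi_\alpha\rangle\langle\phi_\alpha|\,d\alpha$. A periodic operator $c$ has a matrix $c_{mn}(p)$, and $\Pi c$ denotes its diagonal part. For any operator $Y$ we write
$$
Y[s]=e^{isH^0}Ye^{-isH^0},\qquad\text{so that}\qquad c[s]_{mn}=e^{is\lambda_{mn}}c_{mn}.
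$$

### 2.2. Berry connection

Let $A_{mn}=\langle\Psi_m,i\nabla_p\Psi_n\rangle$ and $D_{mn}=\langle\Psi_m,(-i\nabla+p)\Psi_n\rangle$. At a simple eigenvalue $\lambda_n$ we have
$$
D_{nn}=\nabla\lambda_n,\qquad D_{mn}=i\lambda_{mn}A_{mn}\quad(m\ne n). \tag{2.2}
$$
The Berry curvature is
$$
\Omega_n=\nabla_p\times A_{nn}=\sum_{m\neq n}\Omega_{nm},\qquad \Omega_{nm}=iA_{nm}\times A_{mn}. \tag{2.3}
$$

### 2.3. Density matrix and observables

A random operator is *covariant* if shifting the $g_y$ by a lattice vector conjugates it by the same translation. Bounded covariant operators form a von Neumann algebra with the trace per unit volume
$$
\tau(Y)=\mathbb E\operatorname{Tr}(1_\Gamma Y1_\Gamma),\qquad \|Y\|_q=\tau(|Y|^q)^{1/q}.
$$
We write $\|Y\|$ for the essential supremum of the operator norm.

We use the following standard facts [14]. The norms $\|\cdot\|_q$ satisfy Hölder's inequality. They are invariant under adjoints and under multiplication by covariant unitaries, and they are contracted by $\mathbb E$. The space $L^2(\tau)$ consists of the covariant kernels with $\|Y\|_2^2=\mathbb E\|Y1_\Gamma\|_{\rm HS}^2<\infty$. For diagonal operators, $\tau(b)=\int b\,d\alpha$.

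By linearity, it suffices to follow one Fourier mode $e^{i\xi\cdot x}$ of the macroscopic position. Let $f^{in}$ be a measurable function on $\mathcal B$ with $\sup(1+|\lambda|)^k|f^{in}|<\infty$ for every $k$. Let $U(s)$ be the propagator of (2.1). We define covariant operators $\rho_j$ by
$$
\mathbb E_\zeta\,U(j\ell)\,e^{i\varepsilon\xi\cdot z}f^{in}\,U(j\ell)^*=e^{i\varepsilon\xi\cdot z}\rho_j, \tag{2.4}
$$
and put $j(t)=\lfloor t/(\varepsilon\ell)\rfloor$. For $\xi=0$, the current per unit volume is
$$
J^\varepsilon(t)=\tau\big(-i\nabla\,\rho_{j(t)}\big).
$$

## 3. Weyl nodes and energy surfaces

### 3.1. Weyl nodes

Let $d=3$, and let $\mu=\lambda_n(p_0)=\lambda_{n+1}(p_0)$ be an eigenvalue of multiplicity two. For small $q=p-p_0$, the two bands are the eigenvalues of an analytic effective Hamiltonian
$$
\mu+\nu_0\cdot q+\sum_{i=1}^3(\nu_i\cdot q)\sigma_i+O(|q|^2),
$$
where $\sigma_i$ are the Pauli matrices. We call $p_0$ a *Weyl node of type I* if $(\nu_0\cdot q)^2<\sum_{i=1}^3(\nu_i\cdot q)^2$ for all $q\neq0$.

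In that case $\lambda_{n+1,n}^2$ is analytic, with a nondegenerate minimum at $p_0$. For small $q\neq0$,
$$
\mu-\lambda_n\asymp|q|,\qquad\lambda_{n+1}-\mu\asymp|q|,\qquad|\nabla\lambda_n|\asymp|\nabla\lambda_{n+1}|\asymp|\nabla\lambda_{n+1,n}|\asymp1. \tag{3.1}
$$
The outward flux of $\Omega_n$ through a small surface around $p_0$, divided by $2\pi$, equals $\pm1$ [4]. It is the *charge* of the node.

### 3.2. Energy surfaces

The kinetic limit does not use the local form of the crossings. It uses the following lemma, whose proof is deferred to Appendix A.

**Lemma 3.1.** *Suppose that the eigenvalues of $H^0(p)$ are simple for almost every $p$.*

(a) *The integrated density of states $\mathfrak n(\eta)=\int1_{\lambda\le\eta}\,d\alpha$ is real analytic outside a locally finite set $\mathcal T\subset\mathbb R$.*

(b) *There is an open set $\mathcal B_0\subset\mathcal B$ of full measure on which $\lambda$ is simple, $v\ne0$, and the energy surfaces have nonzero second fundamental form.*

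A *window* is a finite union $\mathcal E$ of compact intervals disjoint from $\mathcal T$. Let $\mathcal D$ be the space of bounded functions on $\mathcal B$ that vanish outside $\{\lambda\in\mathcal E\}$ for some window. By (b), $\mathfrak n$ is absolutely continuous, so $\mathcal D$ is dense in $L^2(\mathcal B)$.

## 4. Main results

We first state the assumption on the crystal.

**Assumption 1.** For almost every $p$:

(a) all eigenvalues of $H^0(p)$ are simple;

(b) $\nabla\lambda_m(p)$ and $\nabla\lambda_n(p)$ are linearly independent whenever $m\neq n$.

**Proposition 4.1.** *For every smooth periodic $V$, the potential $\kappa V$ satisfies Assumption 1 for all but countably many $\kappa\in\mathbb R$.*

The proof is in Appendix A. Now put $w_{\alpha\alpha'}=\int w\,\overline{\phi_\alpha}\phi_{\alpha'}\,dz$, which is a bounded function. Define
$$
\Phi f(\alpha)=2\pi\int|w_{\alpha\alpha'}|^2\,\delta\big(\lambda(\alpha)-\lambda(\alpha')\big)f(\alpha')\,d\alpha',\qquad Q_{\rm imp}f=\Phi f-(\Phi1)f,
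$$
$$
Q_{\rm opt}f(n,p)=\frac1\ell\sum_{m\ne n}\big|\hat F(\lambda_{mn})\cdot A_{mn}\big|^2\big(f(m,p)-f(n,p)\big).
$$

The operator $Q_{\rm imp}$ commutes with functions of $\lambda$. On each window it is a bounded symmetric Markov generator. Hence $Q_{\rm imp}-i\xi\cdot v$ generates a contraction semigroup on $L^2(\mathcal B)$, as a direct sum over energy intervals. The operator $Q_{\rm opt}$ is bounded, by (6.4) below.

**Theorem 4.2.** *Let Assumption 1 hold, let $\xi\in\mathbb R^d$, and let $f$ be the mild solution of*
$$
\partial_tf+i\xi\cdot v\,f=Q_{\rm imp}f+Q_{\rm opt}f,\qquad f(0)=f^{in}. \tag{4.1}
$$
*Then, for every $t_*<\infty$,*
$$
\lim_{\varepsilon\to0}\ \sup_{0\le t\le t_*}\big\|\mathbb E\rho_{j(t)}-f(t)\big\|_2=0 .
$$
*If $\xi=0$, then $J^\varepsilon(t)\to J(t)=\int vf(t)\,d\alpha$ uniformly on $[0,t_*]$.*

**Remark 1.** We comment on the scope of the theorem.

- Equation (4.1) is the Fourier transform of (1.2) in $x$. The map $f^{in}\mapsto\mathbb E\rho_j$ contracts $\|\cdot\|_2$, so the theorem can be integrated over $\xi$. This gives (1.2) for initial states $\int e^{i\varepsilon\xi\cdot z}f^{in}_\xi\,d\xi$ with $\int\|f^{in}_\xi\|_2\,d\xi<\infty$.
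- The convergence is strong and includes the vanishing of the interband coherences. The datum may be discontinuous, and its support may contain crossings and critical points.
- The pulse is not assumed small, so (4.1) describes the response to all orders in the intensity.

We turn to the photocurrent. Let $d=3$, $\xi=0$ and $f^{in}=1_{\lambda<\mu}$. Let $J_{\rm circ}$ be half the difference of the limiting currents produced by the pulses $\theta F(s)$ and $\theta F(\ell-s)$. These have the same intensity and opposite helicity. With $v_t=e^{tQ_{\rm imp}}v$, define
$$
\beta(t,\omega)=\frac1{8\pi^2}\sum_{m,n}\int_{\lambda_n<\mu<\lambda_m}\delta(\lambda_{mn}-\omega)\,\big(v_t(m,p)-v_t(n,p)\big)\otimes\Omega_{nm}\,dp. \tag{4.2}
$$

**Assumption 2.** The only multiple eigenvalues equal to $\mu$ are finitely many Weyl nodes of type I, of total charge $C_W$. At all other states of energy $\mu$ we have $v\neq0$.

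**Theorem 4.3.** *Let Assumption 1 hold.*

(a) *As $\theta\to0$, uniformly on bounded time intervals,*
$$
J_{\rm circ}(t)=\frac{\theta^2}{2\pi\ell}\int_0^t\!\!\int_0^\infty\beta(t',\omega)\Big(i\hat F(\omega)\times\overline{\hat F(\omega)}\Big)\,d\omega\,dt'+O(\theta^4).
$$

(b) *If Assumption 2 also holds, there are $\omega_0,C>0$ such that*
$$
\Big|\operatorname{tr}\beta(t,\omega)-\frac{C_W}{4\pi}\Big|\le C(\omega^2+t),\qquad0<\omega<\omega_0,\quad t\ge0 .
$$

(c) *In the setting of* (b), *fix $\omega<\omega_0$. Suppose that any two states of the same energy $\eta$, with $0<|\eta-\mu|\le\omega$, are joined by a finite chain of states of energy $\eta$ with $w_{\alpha_i\alpha_{i+1}}\ne0$. Then $\beta(t,\omega)$ decays exponentially in $t$. The steady response $\int_0^\infty\beta\,dt$ is given by (4.2) with $v_t$ replaced by the vector mean free path $(-Q_{\rm imp})^{-1}v$.*

**Remark 2.** For a long pulse close to $\mathbf Ee^{-i\omega_1s}+\overline{\mathbf E}e^{i\omega_1s}$, the measure $(2\pi\ell)^{-1}\hat F\otimes\overline{\hat F}\,d\omega$ on $(0,\infty)$ is close to $\mathbf E\otimes\overline{\mathbf E}\,\delta_{\omega_1}$. Thus $i\beta(0,\omega)$ is the CPGE tensor of [13], and $1/4\pi$ is their quantum $\pi e^3/h^2$ in our units. The evaluation of its trace is due to them. What is new is that this tensor and its relaxation are obtained from the disordered Schrödinger dynamics. The theorem concerns the leading order in the disorder, so it does not conflict with the corrections found in [28].

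## 5. Multiscale expansion

In this section we treat the impurities without light. Assumption 1(a) is in force, and all kinetic times lie in a fixed interval $[0,t_*]$. The evolution in the interaction picture is
$$
u(t,t')=e^{itH^0/\varepsilon}e^{-i(t-t')H/\varepsilon}e^{-it'H^0/\varepsilon},\qquad\Theta(t,t')Y=u(t,t')\,Y\,u(t,t')^* .
$$

### 5.1. Division of the spectrum and strategy

There are three steps. We first confine the evolution to a window. We then expand it on intervals of small length $h$, with an error that is uniform in $\varepsilon$. Finally we let $\varepsilon\to0$ at fixed $h$.

Fix a window $\mathcal E$ and put $P=1_{\mathcal E}(H^0)$, so that $\tau(P)<\infty$. Constants may depend on $\mathcal E$ and $t_*$, but never on $\varepsilon$. The first step is proved in Appendix B.

**Lemma 5.1.** *Let $P_0$ be the projection of a window contained in the interior of $\mathcal E$. There is a real $\varsigma=P\varsigma\in\mathcal D$ such that the unitary solution of*
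$$
i\partial_t\tilde u(t,t')=\big(\varepsilon^{-1/2}PW[t/\varepsilon]P+\varsigma\big)\tilde u(t,t'),\qquad\tilde u(t',t')=1,
$$
*satisfies $\|(u(t,t')-\tilde u(t,t'))P_0\|_2\to0$, uniformly in $t$ and $t'$.*

For $I=[t',t]$ we write $\tilde u(I)=\tilde u(t,t')$.

### 5.2. Moment estimates

Let $\chi_0$ be the indicator of a ball containing the support of $w$, and let $\chi_y$ be its translates. Define
$$
G_y:L^2(\mathbb R^d)\to L^2(\mathbb R\times\mathbb R^d),\qquad(G_y\psi)(s)=\chi_ye^{-isH^0}P\psi .
$$
For $b=Pb\in\mathcal D$, the operator $G_0bG_y^*$ is convolution in $s$ with $k_y(r)=\chi_0e^{-irH^0}b\chi_y$.

**Lemma 5.2.** *For every interval $I$,*
$$
\|G_y\|\le C,\qquad\varepsilon\sum_yG_y^*1_{I/\varepsilon}G_y\le C|I|. \tag{5.1}
$$
*Moreover,*
$$
\int\|k_0(r)\|_{\rm HS}^2\,dr\le C\|b\|^2,\qquad\sup_r\sum_y\|k_y(r)\|^2_{\rm HS}\le C\|b\|^2. \tag{5.2}
$$
*If in addition $b\in C_c^\infty(\mathcal B_0)$, then $\|G_0bG_y^*\|\to0$ as $|y|\to\infty$.*

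*Proof.* By the coarea formula, $k_y(r)=\int e^{-ir\eta}\hat k_y(\eta)\,d\eta$, where
$$
\hat k_y(\eta)=\int b(\alpha)\,\delta(\lambda(\alpha)-\eta)\,|\chi_0\phi_\alpha\rangle\langle\chi_y\phi_\alpha|\,d\alpha .
$$
This function is supported in $\mathcal E$, and $\|\hat k_y(\eta)\|_{\rm HS}\le C\|b\|\mathfrak n'(\eta)\le C\|b\|$ there. Plancherel's theorem gives the first bound in (5.2). It also gives
$$
\|G_0bG_y^*\|=2\pi\operatorname*{ess\,sup}_\eta\|\hat k_y(\eta)\| .
$$
Taking $b=P$ and $y=0$ bounds $G_0$. The second bounds in (5.1) and (5.2) follow from $\sum_y\chi_y\le C$ and $\|\chi_0b\|_{\rm HS}\le C\|b\|_2$.

For the last claim, note that $\chi_y\phi_\alpha$ is $e^{ip\cdot y}$ times the translate of $\chi_0\phi_\alpha$. Up to this translation, $\hat k_y(\eta)$ is the Fourier transform at $y$ of a smooth density on the energy surface, with values in the Hilbert–Schmidt operators. On the compact support of $b$, at least one principal curvature is nonzero at each point. The Fourier transform is therefore $O(|y|^{-1/2})$, uniformly in $\eta$, by van der Corput's lemma [26, Chapter VIII]. ∎

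We will use (5.1) in the form
$$
\Big\|\sum_y\sqrt\varepsilon\,G_y^*1_{I/\varepsilon}B_y\Big\|_{\rm HS}^2\le C|I|\sum_y\|B_y\|_{\rm HS}^2, \tag{5.3}
$$
which holds for any Hilbert–Schmidt operators $B_y$. Put
$$
X_y(I)=\sqrt\varepsilon\int_{I/\varepsilon}Pw_y[s]P\,ds=\sqrt\varepsilon\,G_y^*1_{I/\varepsilon}w_yG_y,\qquad X(I)=\sum_yg_yX_y(I).
$$
These operators are self-adjoint, and (5.1) gives
$$
\|X_y(I)\|\le C\sqrt\varepsilon,\qquad\sum_yX_y(I)^2\le C|I|. \tag{5.4}
$$

Next let $T_{\mathbf y}$, $\mathbf y\in\mathbb L^n$, be deterministic operators that are covariant under a common translation of the indices. By covariance, for each $i$,
$$
[\![T]\!]^2:=\sum_{\mathbf y}\|T_{\mathbf y}1_\Gamma\|_{\rm HS}^2=\sum_{\mathbf y:\,y_i=0}\|T_{\mathbf y}\|^2_{\rm HS}=\tau\Big(\sum_{\mathbf y}T_{\mathbf y}T_{\mathbf y}^*\Big).
$$
Let $\sum'$ denote summation over pairwise distinct indices. If each $\pi_i(g)$ is either $g$ or $g^2-1$, then
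$$
\Big\|\sum\nolimits'\pi_1(g_{y_1})\cdots\pi_n(g_{y_n})\,T_{\mathbf y}\Big\|_2\le C^n\sqrt{n!}\;[\![T]\!]. \tag{5.5}
$$
Indeed, terms with different sets $\{y_1,\dots,y_n\}$ are orthogonal, and each set occurs $n!$ times.

For a measurable set $\mathcal R\subset(I/\varepsilon)^2$ and $b=Pb\in\mathcal D$, put
$$
\mathbb X^b_{\mathcal R}=\varepsilon\iint_{\mathcal R}PW[s]\,b\,W[s']P\,ds\,ds' .
$$
We write $\mathbb X(I)$ for the case $b=P$ and $\mathcal R=\{(s,s')\in(I/\varepsilon)^2:s'<s\}$.

**Lemma 5.3.** *For $\|b\|\le1$ we have*
$$
\|\mathbb X^b_{\mathcal R}-\mathbb E\mathbb X^b_{\mathcal R}\|_2^2\le C\varepsilon^2|\mathcal R|,\qquad\|\mathbb E\mathbb X_{\mathcal R}^b\|_2^2\le C\varepsilon|I|\iint_{\mathcal R}\|k_0(s-s')\|^2_{\rm HS}\,ds\,ds' . \tag{5.6}
$$
*In particular,*
$$
\|\mathbb X(I)\|_2\le C|I|,\qquad\|X(I)\|_4\le C|I|^{1/2}. \tag{5.7}
$$
*There is $\Sigma=P\Sigma\in L^2(\mathcal B)$, with $2\operatorname{Re}\Sigma=\Phi P$, such that in $L^2(\tau)$*
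$$
\mathbb E\big(X(I)\,b\,X(I')\big)\to|I\cap I'|\,\Phi b,\qquad\mathbb E\mathbb X(I)\to|I|\,\Sigma. \tag{5.8}
$$

*Proof.* We have $\mathbb X^b_{\mathcal R}=\sum g_yg_{y'}T_{yy'}$ with $T_{0y}=\varepsilon G_0^*w_0K_yw_yG_y$, where $K_y$ has the kernel $1_{\mathcal R}(s,s')k_y(s-s')$. By Lemma 5.2, $[\![T]\!]^2\le C\varepsilon^2|\mathcal R|$. Applying (5.5) separately to the terms $y\neq y'$ and $y=y'$ gives the first bound in (5.6). The second follows by applying (5.3) to $\sum_yT_{yy}1_\Gamma$. Then (5.7) follows from (5.2) and the identity $X(I)^2=\mathbb X(I)+\mathbb X(I)^*$.

We turn to the limits. By (5.6) and (5.2), the contribution of $|s-s'|>L$ tends to zero as $L\to\infty$, uniformly in $\varepsilon$. The expectation of the integrand is $c(s-s')[s']$, where $c(r)=\mathbb E(PW[r]bWP)$ is periodic and bounded in $L^2(\tau)$. For fixed $r$, long averages of $c(r)[s']$ over $s'$ converge to $\Pi c(r)$, by Assumption 1(a). On the window,
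$$
\Pi c(r)(\alpha)=e^{ir\lambda(\alpha)}\langle w\phi_\alpha,k_0(r)w\phi_\alpha\rangle .
$$
By Plancherel's theorem, the integrals of $e^{ir\eta}k_0(r)$ over $[-L,L]$ and over $[0,L]$ converge in $L^2(d\eta;{\rm HS})$ as $L\to\infty$. The first limit is $2\pi\hat k_0(\eta)$. Since $\mathfrak n'$ is bounded on $\mathcal E$, the corresponding integrals of $\Pi c(r)$ converge in $L^2(d\alpha)$. The first limit is $\Phi b$. For $b=P$, the second defines $\Sigma$. The relation $2\operatorname{Re}\Sigma=\Phi P$ follows from $X^2=\mathbb X+\mathbb X^*$. ∎

### 5.3. The expansion of the propagator

The next proposition replaces the estimate of the remainder in a Duhamel expansion. For $h=|I|\le1$, define the unitary
$$
Z(I)=e^{-iX(I)}e^{-iB(I)},\qquad B(I)=\frac1{2i}\big(\mathbb X(I)-\mathbb X(I)^*\big)+h\varsigma .
$$

**Proposition 5.4.** *Uniformly in $\varepsilon$,*
$$
\|\tilde u(I)-Z(I)\|_1\le Ch^{3/2},\qquad\|\tilde u(I)-1\|_2\le Ch^{1/2}. \tag{5.9}
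$$
*For $b=Pb\in\mathcal D$,*
$$
\limsup_{\varepsilon\to0}\big\|\mathbb E\big(\tilde u(I)^*b\,\tilde u(I)\big)-b-hQ_{\rm imp}b\big\|_1\le C\|b\|h^{3/2}. \tag{5.10}
$$

*Proof.* The operators $X$, $\mathbb X$ and $B$ act on the range of $P$, where $\tau$ is finite. Hence (5.7), Taylor's formula and Hölder's inequality give
$$
\|Z-1+iX\|_2\le Ch,\qquad\|Z-1+iX+\mathbb X+ih\varsigma\|_1\le Ch^{3/2}. \tag{5.11}
$$

Let $I_1$ and $I_2$ be the earlier and later halves of $I$. Then
$$
X(I)=X(I_1)+X(I_2),\qquad\mathbb X(I)=\mathbb X(I_1)+\mathbb X(I_2)+X(I_2)X(I_1).
$$
Write $Z_i=Z(I_i)$ and $Z_2Z_1-1=(Z_2-1)+(Z_1-1)+(Z_2-1)(Z_1-1)$. Use the second bound in (5.11) for the first two terms, and the first bound for the product. We obtain
$$
\|Z(I_2)Z(I_1)-Z(I)\|_1\le Ch^{3/2}.
$$

Let $Z^{(k)}$ be the time-ordered product of $Z$ over the $2^k$ dyadic subintervals of $I$. All its factors are unitary, so
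$$
\|Z^{(k+1)}-Z^{(k)}\|_1\le2^k\,C(2^{-k}h)^{3/2}.
$$
At fixed $\varepsilon$ the generator of $\tilde u$ is bounded, and $\|Z(I')-\tilde u(I')\|\le C_\varepsilon|I'|^2$ for every subinterval $I'$. Thus $Z^{(k)}\to\tilde u(I)$. Summing over $k$ proves the first bound in (5.9). The second follows from (5.11) and $\|Y\|_2^2\le\|Y\|\,\|Y\|_1$.

Finally, $\varsigma$ commutes with $b$. So (5.9) and (5.11) give
$$
\big\|\tilde u^*b\tilde u-b-i[X,b]-XbX+\mathbb X^*b+b\mathbb X\big\|_1\le C\|b\|h^{3/2}.
$$
Taking expectations and using (5.8) proves (5.10). ∎

### 5.4. The limit system

It remains to show that disjoint time intervals decouple. We consider families $Y=(Y^\varepsilon)$ in $L^2(\tau)$, with the seminorm
$$
|Y|_*=\limsup_{\varepsilon\to0}\|Y^\varepsilon\|_2 .
$$
We write $Y\approx Y'$ if $|Y-Y'|_*=0$. A family is *bounded* if $\sup_\varepsilon\|Y^\varepsilon\|<\infty$.

A *word* of length $n\geq0$ over an interval $I$ is a family
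$$
Y=\sum\nolimits'g_{y_1}\cdots g_{y_n}T_{\mathbf y},\qquad T_{\mathbf y}=b_0X_{y_1}(I_1)b_1\cdots X_{y_n}(I_n)b_n. \tag{5.12}
$$
Here $b_i\in\mathcal D$ and the intervals $I_i\subset I$ do not depend on $\varepsilon$. The $X_y$ are formed with any window that contains the energy supports of the $b_i$; the choice does not matter. By (5.4) and (5.5),
$$
[\![T]\!]\le C^n\|b_0\|_2\prod_{i\ge1}\|b_i\|,\qquad\|Y\|_2\le C^n\sqrt{n!}\,\|b_0\|_2\prod_{i\ge1}\|b_i\|. \tag{5.13}
$$
These bounds also hold when $b_0$ is any periodic operator. Words of different lengths are orthogonal, and words of positive length have mean zero.

Let $\mathcal W(I)$ be the closure, for $|\cdot|_*$, of the span of the words over $I$. It contains $L^2(\mathcal B)$. It is stable under adjoints and under multiplication by bounded diagonal operators. Every $Y\in\mathcal W(I)$ has a limiting mean
$$
\langle Y\rangle=\lim_{\varepsilon\to0}\mathbb EY^\varepsilon\in L^2(\mathcal B),
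$$
where the limit is in $\|\cdot\|_2$.

The next lemma says that a new factor $X$ is asymptotically correlated only with the factor next to it.

**Lemma 5.5.** *Let $Y$ be the word (5.12). Then $X(I_0)Y\approx Y^++Y^-$, where*
$$
Y^+=\sum\nolimits'g_{y_0}g_{y_1}\cdots g_{y_n}X_{y_0}(I_0)T_{\mathbf y},
$$
$$
Y^-=|I_0\cap I_1|\sum\nolimits'g_{y_2}\cdots g_{y_n}\,\Phi(Pb_0)\,b_1X_{y_2}(I_2)\cdots b_n .
$$
*These are words of lengths $n+1$ and $n-1$, with $Y^-=0$ if $n=0$.*

*Proof.* We may replace $b_0$ by $Pb_0$, prove the claim in a window containing all the supports, and then multiply by $P$ on the left. So we work in a single window.

The terms of $X(I_0)Y$ with $y_0\notin\{y_1,\dots,y_n\}$ give $Y^+$. Fix $i\geq1$. The terms with $y_0=y_i$ are
$$
\sum\nolimits'g_{y_i}^2\prod_{l\ne i}g_{y_l}\;X_{y_i}(I_0)T_{\mathbf y}.
$$
By (5.4), $[\![X_{y_i}(I_0)T]\!]=O(\sqrt\varepsilon)$. Hence, by (5.5), replacing $g_{y_i}^2$ by $1$ costs $O(\sqrt\varepsilon)$. For the same reason, adding the terms with $y_i=y_l$ for some $l\neq i$ costs $O(\sqrt\varepsilon)$. We are left with a sum over distinct indices $\mathbf y'=(y_l)_{l\neq i}$, with coefficients
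$$
\tilde T_{\mathbf y'}=\sum_{y_i}X_{y_i}(I_0)T_{\mathbf y}.
$$

If $i=1$, the sum over $y_1$ produces the leading factor $\mathbb E(X(I_0)b_0X(I_1))$. By (5.8) and (5.13), this contribution is $\approx Y^-$.

If $i\ge2$, we show that $[\![\tilde T]\!]\to0$. By (5.3) and covariance,
$$
[\![\tilde T]\!]^2\le C\sum_{\mathbf y:\,y_i=0}\|G_0T_{\mathbf y}\|_{\rm HS}^2 .
$$
The square root of the right side is a seminorm in $b_0$. By (5.13) it is at most $C\|b_0\|_2$, uniformly in $\varepsilon$. By Lemma 3.1(b), we may therefore assume $b_0\in C_c^\infty(\mathcal B_0)$.

Since $i\ge2$, the index $y_1$ is unconstrained. Summing over it first, and using (5.13) for the remaining factors, bounds the right side by
$$
C\Big\|\sum_y\big(G_0b_0X_y(I_1)\big)^*\big(G_0b_0X_y(I_1)\big)\Big\| .
$$
The terms with $|y|\le R$ contribute $O(\varepsilon R^d)$. For the others we write
$$
G_0b_0X_y(I_1)=\sqrt\varepsilon\,(G_0b_0G_y^*)\,w_y1_{I_1/\varepsilon}G_y .
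$$
By (5.1), they contribute at most $C\sup_{|y|>R}\|G_0b_0G_y^*\|^2$. Let $\varepsilon\to0$ and then $R\to\infty$, using Lemma 5.2. ∎

**Lemma 5.6.** (a) *If $Y\in\mathcal W(I)$, $Y'\in\mathcal W(I')$ and $|I\cap I'|=0$, then*
$$
\tau(Y'^*Y)\to\int\overline{\langle Y'\rangle}\,\langle Y\rangle\,d\alpha .
$$

(b) *If $Y\in\mathcal W(I)$ is bounded and $I'\subset I$, then the products of $Y$ with $\tilde u(I')$ or $\tilde u(I')^*$, on either side, belong to $\mathcal W(I)$.*

*Proof.* (a) By density and orthogonality, it suffices to consider two words of the same length $n\ge1$. We use a window containing all their supports. By Lemma 5.5, $Y'\approx b_0'X(I_1')Y''-Y'''$, where $Y''$ is a word of length $n-1$, and $Y'''$ is zero or a word of length $n-2$. Hence
$$
\tau(Y'^*Y)=\tau\big(Y''^*X(I_1')\,\overline{b_0'}\,Y\big)+o(1).
$$
Since $|I_1'\cap I_1|=0$, Lemma 5.5 shows that $X(I_1')\overline{b'_0}Y$ is equivalent to a word of length $n+1$. That word is orthogonal to $Y''$.

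(b) Let $\mathcal N$ be the set of bounded families $B$ such that left multiplication by $B$ and by $B^*$ preserves $\mathcal W(I)$. It is a $*$-algebra containing the bounded diagonal operators. It is closed under limits in operator norm that are uniform in $\varepsilon$.

We first show that $e^{i\theta X}\in\mathcal N$ for $X=X(I')$, $I'\subset I$ and $\theta\in\mathbb R$. Let $Y_0$ be a word of length $n$, and define $Y_{k+1}=Y_k^++Y_k^-$ term by term. Then $XY_k\approx Y_{k+1}$. Each $Y_k$ is a sum of at most $2^k$ words of length at most $n+k$, all in one window, on which $\Phi$ is bounded. So (5.13) gives
$$
|Y_k|_*\le C^{k+1}\sqrt{(n+k)!}\,.
$$
Differentiating $e^{-i\theta X}\sum_{k<N}(i\theta)^kY_k/k!$ in $\theta$ and integrating back, we obtain
$$
\Big|e^{i\theta X}Y_0-\sum_{k<N}\frac{(i\theta)^k}{k!}Y_k\Big|_*\le\frac{|\theta|^N}{N!}|Y_N|_* .
$$
The right side tends to zero as $N\to\infty$. Since $e^{i\theta X}$ acts isometrically, it belongs to $\mathcal N$.

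Next divide $I'$ into $N$ equal consecutive intervals $I_1,\dots,I_N$. Then
$$
\mathbb X(I')=\sum_{k>l}X(I_k)X(I_l)+\sum_k\mathbb X(I_k).
$$
By (5.6), applied to the union of the $N$ triangles, and by (5.8),
$$
\Big|\sum_k\mathbb X(I_k)-|I'|\Sigma\Big|_*\le CN^{-1/2}.
$$
We approximate $\Sigma$ by a bounded function. We approximate each $X(I_k)$ by $\theta^{-1}\sin(\theta X(I_k))\in\mathcal N$, with an error in $\|\cdot\|_2$ of at most $|\theta|\,\|X(I_k)^2\|_2\le C|\theta|$. It follows that $B(I')$ is approximated arbitrarily well, in $\limsup_\varepsilon\|\cdot\|_1$, by self-adjoint elements $B'$ of $\mathcal N$.

Now $e^{-iB'}\in\mathcal N$ and $\|e^{-iB}-e^{-iB'}\|_1\le\|B-B'\|_1$. So each $Z(I')$ is approximated in the same sense by unitaries of $\mathcal N$. Applying (5.9) on a fine partition shows that $\tilde u(I')$ is too. For differences of unitaries, $\|\cdot\|_2^2\le2\|\cdot\|_1$. Since $Y$ is bounded, $\tilde u(I')Y$ and $\tilde u(I')^*Y$ belong to $\mathcal W(I)$. Taking adjoints gives the products on the right. ∎

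We can now prove that the limit is Markovian.

**Proposition 5.7.** *Let $Y\in\mathcal W([0,t'])$ be bounded and let $t\ge t'$. Then $\Theta(t,t')Y\in\mathcal W([0,t])$, and*
$$
\langle\Theta(t,t')Y\rangle=e^{(t-t')Q_{\rm imp}}\langle Y\rangle .
$$

*Proof.* The family $Y$ is approximated by $P_0YP_0$ for large windows, and both evolutions are contractions. So we may assume $Y=P_0YP_0$. Choose $\mathcal E$ as in Lemma 5.1. Then
$$
\Theta(t,t')Y\approx Y(t):=\tilde u(t,t')\,Y\,\tilde u(t,t')^* .
$$
By Lemma 5.6(b), $Y(t)\in\mathcal W([0,t])$. Its mean $f(t)=\langle Y(t)\rangle$ is supported in the window and bounded by $\sup_\varepsilon\|Y^\varepsilon\|$.

Let $I=[t,t+h]$ and $b=Pb\in\mathcal D$. Again by Lemma 5.6(b), $\tilde u(I)^*b\tilde u(I)\in\mathcal W(I)$. Lemma 5.6(a) and (5.10) give
$$
\int bf(t+h)=\lim_{\varepsilon\to0}\tau\big(\tilde u(I)^*b\,\tilde u(I)\,Y(t)\big)=\int(b+hQ_{\rm imp}b)f(t)+O(\|b\|h^{3/2}).
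$$
On the window, $Q_{\rm imp}$ is symmetric and bounded on $L^1$. Therefore $\|f(t+h)-e^{hQ_{\rm imp}}f(t)\|_1\le Ch^{3/2}$. Sum over a partition of $[t',t]$ and let $h\to0$. ∎

## 6. Kinetic limit and asymptotic expansion of the current

In this section we add the light and the transport term. Both change the averaged state by $O(\varepsilon)$ during one pulse.

### 6.1. The effect of one pulse

Choose $c_0$ such that $H+c_0\ge1$ and $H^0+c_0\geq1$, and put
$$
\|Y\|_{(k)}=\|(H+c_0)^k\,Y\,(H+c_0)^k\| .
$$
All derivatives of $V$ and $W$ are bounded. So replacing $H+c_0$ by $H^0+c_0$ or by $1-\Delta$ gives equivalent norms, uniformly in $\varepsilon$. Since $d\le3$, we have $(H^0+c_0)^{-1}\in L^2(\tau)$. Hence $\|Y\|_1+\|Y\|_2\le C\|Y\|_{(1)}$ for covariant $Y$.

Let $V_1(s)=(a(s)\cdot\nabla V)[s]$, and define the periodic operators
$$
M=\int_0^\ell V_1(s)\,ds,\qquad D_\xi=\frac1\ell\int_0^\ell(-i\xi\cdot\nabla)[s]\,ds,
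$$
$$
M_2=\iint_{0<s'<s<\ell}V_1(s)V_1(s')\,ds'ds+\frac i2\int_0^\ell\big((a(s)\cdot\nabla)^2V\big)[s]\,ds .
$$
Then $M=M^*$ and $M_2+M_2^*=M^2$. Both $M$ and $M_2$ are bounded on every Sobolev space. Set
$$
\mathcal K_{\rm opt}Y=\ell^{-1}\big(MYM-M_2Y-YM_2^*\big),\qquad\mathcal KY=\mathcal K_{\rm opt}Y-iD_\xi Y .
$$

**Lemma 6.1.** *For $\varepsilon\ell j\le t_*$ we have $\|\rho_j\|_{(k)}\le C_k$ for every $k$, and*
$$
\big\|\rho_{j+1}-e^{-i\ell H}(\rho_j+\varepsilon\ell\,\mathcal K\rho_j)e^{i\ell H}\big\|_2\le C\varepsilon^{3/2}. \tag{6.1}
$$

*Proof.* Consider a pulse with sign $\zeta$ on $[0,\ell]$, and let $q(s)=\sqrt\varepsilon\,\zeta a(s)$. We use the Kramers–Henneberger substitution
$$
\psi(s,z)=e^{-\frac i2\int_0^s|\dot q|^2}\,e^{i\dot q\cdot z}\,\tilde\psi(s,z-q).
$$
It turns (2.1) into the equation with potential $(V+\sqrt\varepsilon W)(z+q(s))$ and no field. At $s=0$ and $s=\ell$ the substitution is a scalar phase.

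Let $U_\zeta$ be the propagator of the new equation over the pulse. We expand the potential in $q$ and use the Dyson series around $H$. On every Sobolev space, $e^{-isH}=e^{-isH^0}+O(\sqrt\varepsilon)$ for $|s|\le\ell$. Thus, in the operator norm of each such space,
$$
e^{i\ell H}U_\zeta=1-i\sqrt\varepsilon\,\zeta M^\varepsilon-\varepsilon M_2+O(\varepsilon^{3/2}),\qquad M^\varepsilon=M+O(\sqrt\varepsilon), \tag{6.2}
$$
where $M^\varepsilon$ is self-adjoint and does not depend on $\zeta$.

Let $\gamma_j=e^{i\varepsilon\xi\cdot z}\rho_j$. The sign of the next pulse is independent of the earlier ones, so averaging (6.2) gives
$$
\big\|\gamma_{j+1}-e^{-i\ell H}(\gamma_j+\varepsilon\ell\,\mathcal K_{\rm opt}\gamma_j)e^{i\ell H}\big\|_{(k)}\le C_k\varepsilon^{3/2}\|\gamma_j\|_{(k)}. \tag{6.3}
$$
Conjugation by $e^{-i\ell H}$ preserves $\|\cdot\|_{(k)}$. Hence $\|\gamma_{j+1}\|_{(k)}\le(1+C_k\varepsilon)\|\gamma_j\|_{(k)}$, which proves the bounds on $\rho_j$.

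Finally, $e^{-i\varepsilon\xi\cdot z}He^{i\varepsilon\xi\cdot z}=H-i\varepsilon\xi\cdot\nabla+\varepsilon^2|\xi|^2/2$, and likewise for $H^0$. By Duhamel's formula, this conjugation changes $M$ and $M_2$ by $O(\varepsilon)$. It changes $e^{-i\ell H}$ into $e^{-i\ell H}(1-i\varepsilon\ell D_\xi)+O(\varepsilon^{3/2})$. The errors lose at most two derivatives. Inserting this into (6.3) gives (6.1). ∎

Since $\nabla V=i[-i\nabla,H^0]$, formula (2.2) gives $(\nabla V)_{nn}=0$ and $(\nabla V)_{mn}=\lambda_{mn}^2A_{mn}$ for $m\neq n$. Therefore $M_{mn}=-\hat F(\lambda_{mn})\cdot A_{mn}$ for $m\neq n$. For diagonal $f$ this yields
$$
\Pi\mathcal K_{\rm opt}f=Q_{\rm opt}f,\qquad\Pi D_\xi=\xi\cdot v. \tag{6.4}
$$

### 6.2. Averaging over many pulses

The next lemma is the only place where Assumption 1(b) is used. It shows that optical transitions do not take the state out of the spaces $\mathcal W$.

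**Lemma 6.2.** *Let $c,c'$ be bounded periodic operators, and let $Y\in\mathcal W(I)$. For $t'<t$, let $\operatorname{Av}$ denote the average over $j(t')\le j<j(t)$. Then*
$$
\operatorname{Av}\,c[j\ell]\,Y\,c'[j\ell]\;\approx\;(\Pi c)\big(Y-\langle Y\rangle\big)(\Pi c')+\Pi\big(c\langle Y\rangle c'\big).
$$
*In particular, the left side belongs to $\mathcal W(I)$ and has mean $\Pi(c\langle Y\rangle c')$.*

*Proof.* Both sides are continuous in $Y$, so we may take $Y$ to be a word. If its length is zero, the left side is $\operatorname{Av}(cYc')[j\ell]$. For $m\ne n$ we have $\nabla\lambda_{mn}\neq0$ almost everywhere, and so $\ell\lambda_{mn}\notin2\pi\mathbb Z$ almost everywhere. Dominated convergence gives the limit $\Pi(cYc')$.

Now let $Y$ have positive length. It suffices to show that the left side is $\approx0$ when $\Pi c=0$, for every $c'$. The corresponding statement for $c'$ then follows by taking adjoints.

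Write $Y=b_0Y_0$, where $Y_0$ is the word with leading factor $P$. By (5.13), we may approximate $cb_0$ in $L^2(\tau)$. So we may replace it by an operator $e=eP$ with a single bounded entry $e_{mn}(p)$, where $m\ne n$. Then $e[j'\ell]^*e[j\ell]$ is the diagonal operator $b^{(j-j')}$, where
$$
b^{(k)}(n,p)=|e_{mn}(p)|^2\exp\big(ik\ell\lambda_{mn}(p)\big),
$$
and $b^{(k)}$ vanishes on the other bands.

Consider a block of $L$ consecutive indices. Apply (5.5) and expand $[\![\cdot]\!]^2$ as a double sum over $j,j'$. In each term, the sum over $y_1$ gives $\mathbb E(X(I_1)b^{(j-j')}X(I_1))$. By cyclicity of $\tau$, this factor is paired with an operator whose norm is bounded by (5.4). Hence
$$
\Big\|\frac1L\sum_je[j\ell]\,Y_0\,c'[j\ell]\Big\|_2^2\le\frac C{L^2}\sum_{j,j'}\big\|\mathbb E\big(X(I_1)b^{(j-j')}X(I_1)\big)\big\|_1 .
$$
The right side does not depend on the position of the block. By (5.8), its limit as $\varepsilon\to0$ is at most $CL^{-1}\sum_{|k|<L}\|\Phi b^{(k)}\|_1$.

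By Assumption 1(b) and the coarea formula, on almost every level set of $\lambda_n$ the tangential gradient of $\lambda_{mn}$ is nonzero almost everywhere. So $\lambda_{mn}$ maps the surface measure to an absolutely continuous measure. The Riemann–Lebesgue lemma gives $\Phi b^{(k)}(\alpha)\to0$ as $|k|\to\infty$, for almost every $\alpha$. By dominated convergence, $\|\Phi b^{(k)}\|_1\to0$. We divide the average into blocks and let $L\to\infty$. ∎

### 6.3. Proof of Theorem 4.2

*Step 1: the interaction picture.* Put $t_j=\varepsilon\ell j$, $\varrho_j=\rho_j[j\ell]$ and $\varrho(t)=\varrho_{j(t)}$. Let $\mathcal K_j$ be $\mathcal K$ with $M$, $M_2$, $D_\xi$ replaced by $M[j\ell]$, $M_2[j\ell]$, $D_\xi[j\ell]$. Moving a time argument of $u$ by $O(\varepsilon)$ changes $u$ by $O(\sqrt\varepsilon)$ in norm. So iterating (6.1) gives, in $L^2(\tau)$,
$$
\varrho(t)=\Theta(t,t')\Big(\varrho(t')+\varepsilon\ell\sum_{j(t')\le j<j(t)}\Theta(t',t_j)\mathcal K_j\varrho_j\Big)+O(\sqrt\varepsilon). \tag{6.5}
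$$

*Step 2: continuity in time.* For any window projection $P_0$,
$$
\|(u-1)(H^0+c_0)^{-1}\|_2\le2\|(1-P_0)(H^0+c_0)^{-1}\|_2+\|(u-1)P_0\|_2 .
$$
The first term is small for a large window. The second is controlled by Lemma 5.1 and (5.9). Hence there is a function $\delta(h)\ge h$, tending to zero with $h$, such that
$$
\|\Theta(t,t')Y-Y\|_2\le\big(\delta(h)+o(1)\big)\|Y\|_{(1)}\qquad\text{for }|t-t'|\le h, \tag{6.6}
$$
uniformly in $t$, $t'$ and $Y$. By Lemma 6.1, $\|\mathcal K_j\varrho_j\|_{(1)}\le C$. So (6.5) gives
$$
\sup_{|t-t'|\le h}\|\varrho(t)-\varrho(t')\|_2\le C\delta(h)+o(1). \tag{6.7}
$$

*Step 3: splitting.* Let $P_R=1_{H^0\le R}$. Let $\mathcal K_j^R$ be $\mathcal K_j$ with $D_\xi$ replaced by the bounded operator $P_RD_\xi P_R$. Lemma 6.1 gives $\|(\mathcal K_j-\mathcal K_j^R)\varrho_j\|_2\le C/R$. For $I=[t',t]$ of length $h$, put
$$
S_I=\varepsilon\ell\sum_{j(t')\le j<j(t)}\mathcal K_j^R .
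$$
By (6.5)–(6.7),
$$
\big|\varrho(t)-\Theta(t,t')(1+S_I)\varrho(t')\big|_*\le h\big(C/R+C_R\delta(h)\big). \tag{6.8}
$$
On $L^2(\tau)$, the map $S_I$ is the sum of a skew-adjoint map of norm $O_R(h)$ and a map of norm $O(h)$. Therefore $1+S_I$ has norm at most $1+Ch+C_Rh^2$ for small $\varepsilon$, where $C$ does not depend on $R$.

Fix $t$ and let $h=t/N$. Define $Y_0=f^{in}$ and
$$
Y_{k+1}=\Theta((k+1)h,kh)\big(1+S_{[kh,(k+1)h]}\big)Y_k .
$$
Then (6.8) gives
$$
|\varrho(t)-Y_N|_*\le t\,e^{t(C+C_Rh)}\big(C/R+C_R\delta(h)\big). \tag{6.9}
$$

*Step 4: the limit.* By induction, Lemma 6.2 and Proposition 5.7 show that $Y_k$ is a bounded element of $\mathcal W([0,kh])$. Together with (6.4), they give
$$
\langle Y_N\rangle=\Big(e^{hQ_{\rm imp}}\big(1+h(Q_{\rm opt}-iP_R\,\xi\cdot v)\big)\Big)^Nf^{in}.
$$
By Trotter's formula, this converges as $N\to\infty$ to the solution of (4.1) with $\xi\cdot v$ replaced by $P_R\,\xi\cdot v$.

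As $R\to\infty$, that solution converges to $f(t)$. Indeed, the semigroups without $Q_{\rm opt}$ agree on $\{\lambda\le R\}$, and $Q_{\rm opt}$ is a bounded perturbation. The right side of (6.9) vanishes in the same order of limits. Thus $\mathbb E\varrho(t)\to f(t)$. The convergence is uniform in $t$ by (6.7). Since $f(t)$ commutes with $H^0$,
$$
\|\mathbb E\rho_{j(t)}-f(t)\|_2=\|\mathbb E\varrho(t)-f(t)\|_2\to0 .
$$

For the current, Lemma 6.1 gives $J^\varepsilon(t)=\tau\big(P_R(-i\nabla)\mathbb E\rho_{j(t)}\big)+O(1/R)$. The operator $P_R(-i\nabla)$ belongs to $L^2(\tau)$ and has diagonal part $P_Rv$. Letting $\varepsilon\to0$ and then $R\to\infty$ finishes the proof. ∎

### 6.4. Proof of Theorem 4.3

(a) We use the norms $\sup(1+|\lambda|)^k|f|$. The semigroup $e^{tQ_{\rm imp}}$ contracts them, and $Q_{\rm opt}$ is bounded for them by (6.4). Since $Q_{\rm imp}f^{in}=0$, Duhamel's formula gives
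$$
f(t)=f^{in}+\theta^2\int_0^te^{t'Q_{\rm imp}}Q_{\rm opt}f^{in}\,dt'+O(\theta^4)
$$
in each of these norms. Also $|v_t|\le C(1+|\lambda|)^{1/2}$. For every $\eta$, periodicity gives
$$
\int v\,1_{\lambda<\eta}\,d\alpha=\int\nabla_p\min(\lambda,\eta)\,d\alpha=0. \tag{6.10}
$$
By the symmetry of both collision operators, it follows that
$$
J(t)=\frac{\theta^2}\ell\int_0^t\sum_{m,n}\int_{\lambda_n<\mu<\lambda_m}\big|\hat F(\lambda_{mn})\cdot A_{mn}\big|^2\big(v_{t'}(m,p)-v_{t'}(n,p)\big)\frac{dp}{(2\pi)^3}\,dt'+O(\theta^4).
$$
Reversing the pulse replaces $\hat F$ by its complex conjugate, up to a phase. Moreover,
$$
|\hat F\cdot A_{mn}|^2-|\overline{\hat F}\cdot A_{mn}|^2=\big(i\hat F\times\overline{\hat F}\big)\cdot\Omega_{nm}.
$$
The coarea formula now gives (a). The integrals converge absolutely, because $\hat F(\omega)=-\omega^2\hat a(\omega)$ and $\sum_m\lambda_{mn}^2|A_{mn}|^2$ is bounded for $\lambda_n<\mu$.

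(b) Let $\omega$ be small. If $\lambda_n(p)<\mu<\lambda_m(p)$ and $\lambda_{mn}(p)=\omega$, then two eigenvalues lie within $\omega$ of $\mu$. By compactness and Assumption 2, $p$ is close to a node and $m=n+1$. Conversely, by (3.1), the whole surface $\{\lambda_{n+1,n}=\omega\}$ around each node contributes to (4.2). It is a smooth closed surface of area $O(\omega^2)$, and $\nabla\lambda_{n+1,n}$ points outward. Hence
$$
\operatorname{tr}\beta(0,\omega)=\frac1{8\pi^2}\sum_{\rm nodes}\oint\Omega_{n,n+1}\cdot dS .
$$
By (2.2) and (2.3), $\Omega_n-\Omega_{n,n+1}$ is bounded near the node. Thus $\operatorname{tr}\beta(0,\omega)=C_W/4\pi+O(\omega^2)$.

By Assumption 2 and (3.1), $\mathfrak n'$ is bounded near $\mu$. So $|v_t-v|\le Ct$ at those energies. On the resonant surfaces, $|\Omega_{n,n+1}|\le C\omega^{-2}$ and $|\nabla\lambda_{n+1,n}|\asymp1$. Therefore $|\beta(t,\omega)-\beta(0,\omega)|\le Ct$.

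(c) By (3.1), only energies with $c\omega\le|\eta-\mu|\le\omega$ occur in (4.2), for some $c>0$. The corresponding energy surfaces form a compact family of smooth compact manifolds, and $|w_{\alpha\alpha'}|^2$ is continuous on them. On nonnegative functions on these surfaces,
$$
e^{Q_{\rm imp}}\ge e^{-\sup\Phi1}\sum_{k\ge1}\frac{\Phi^k}{k!}.
$$
The kernel of the right side is continuous, and it is positive everywhere by the hypothesis. By compactness it is bounded below.

Consequently $e^{Q_{\rm imp}}$ reduces the oscillation of a function on each surface by a fixed factor, which is Doeblin's argument. So $v_t$ converges exponentially to the mean of $v$ for the measure $\delta(\lambda-\eta)\,d\alpha$. That mean is zero, as one sees by differentiating (6.10) in $\eta$. Thus $\int_0^\infty v_t\,dt=(-Q_{\rm imp})^{-1}v$, and (c) follows. ∎

## 7. Conclusion

We have derived the Boltzmann equation for Bloch electrons with impurity scattering and optical transitions, for all kinetic times and without conditions on the band crossings. For Weyl nodes, it gives both the quantized injection rate and the steady photocurrent. The argument rests on a fourth moment bound, on unitarity, and on the absence of flat pieces in the energy surfaces.

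Several questions remain. The proof gives no rate of convergence, so it does not reach the diffusive times of [15, 7]. Our initial states are density matrices of a Fermi gas, whereas [16] treats WKB wave functions. We have not treated light that stays coherent over the collision time, a static electric field, or interactions between the electrons.

## Appendix A. Some properties of the bands

Near any $p_0$, the eigenvalues below a level outside the spectrum of $H^0(p_0)$ are the ordered roots of a monic polynomial. Its coefficients are analytic in $p$ [19, Chapter VII]. In particular, simple eigenvalues are analytic.

### A.1. Proof of Lemma 3.1

(a) Ordered real roots are semialgebraic functions of the coefficients. So each $\lambda_n$ is globally subanalytic on a closed unit cell.

We use the theorem of Comte, Lion and Rolin [12]: the volume of the fibres of a bounded, globally subanalytic set is a polynomial in globally subanalytic functions of the parameter and their logarithms. We apply it to the sets $\{(\eta,p):\lambda_n(p)\le\eta\}$, with $\eta$ in a bounded interval. Only finitely many of these sets are nonempty. A globally subanalytic function of one variable is analytic outside a finite set, and (a) follows.

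(b) We first show that no $\lambda_n$ is constant on a line segment. This is Thomas's argument [27], adapted to an arbitrary direction.

Fix $p$, a real number $\eta$ and a unit vector $\mathbf e$. For $k\in\mathbb L^*$, put $q=p+k$, and let $q_\perp$ be its component orthogonal to $\mathbf e$. For $\mathfrak z\in\mathbb C$,
$$
(q+\mathfrak z\mathbf e)^2=(\mathfrak z-\mathfrak z_k)(\mathfrak z-\overline{\mathfrak z_k}),\qquad\mathfrak z_k=-q\cdot\mathbf e+i|q_\perp| .
$$
Only $O(R^{d-2})$ of the points $\mathfrak z_k$ lie within distance one of the square $[0,1]+i[R,R+1]$. Since $d\le3$, the discs of radius $R^{-3/4}$ around them have total area $O(R^{-1/2})$. For large $R$, some $\mathfrak z$ in the square lies outside all these discs.

For this $\mathfrak z$ we have $|(q+\mathfrak z\mathbf e)^2|\ge R^{1/4}$ for every $k$. Hence $H^0(p+\mathfrak z\mathbf e)-\eta$ is invertible, by a Neumann series. By the analytic Fredholm theorem, it is invertible for all $\mathfrak z$ outside a discrete set. This proves the claim.

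Now consider the open set of full measure where $\lambda$ is simple. Let $\mathcal B_0$ be the subset on which the analytic matrix
$$
(|v|^2-v\otimes v)\,(\nabla^2\lambda)\,(|v|^2-v\otimes v)
$$
is nonzero. The properties in (b) hold on $\mathcal B_0$. If this matrix vanished on a set of positive measure, it would vanish on an open set. There, either $v\equiv0$ or some level set contains a piece of a hyperplane. In both cases $\lambda$ is constant on a segment, which is impossible. ∎

### A.2. Proof of Proposition 4.1

Choose a countable dense set of points $p$ such that the vectors $p+k$, $k\in\mathbb L^*$, have distinct lengths and are pairwise linearly independent. This only requires avoiding countably many hyperplanes.

Fix such a $p$. By Rellich's theorem [19, Theorem VII.3.9], the eigenvalues of $\frac12(-i\nabla+p)^2+\kappa V$ and an orthonormal basis of eigenfunctions can be labelled analytically in $\kappa\in\mathbb R$. Consider the differences of the eigenvalues, and the wedge products of the expectations of $-i\nabla+p$. They are analytic in $\kappa$ and nonzero at $\kappa=0$. So each has countably many zeros. For $\kappa$ outside a countable set, both conditions of Assumption 1 therefore hold at all the chosen points.

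For such $\kappa$, the discriminants of the local polynomials do not vanish identically. This gives Assumption 1(a). On each component of the open set where $\lambda_m$ and $\lambda_n$ are simple, $\nabla\lambda_m\wedge\nabla\lambda_n$ is analytic and not identically zero. This gives Assumption 1(b). ∎

## Appendix B. Proof of Lemma 5.1

### B.1. Elimination of the states outside the window

Let $\bar P=1-P$. Choose $\vartheta\in C_c^\infty(\operatorname{int}\mathcal E)$ with $0\le\vartheta\le1$, equal to one on the window of $P_0$. We have $\|e^{-irH}-e^{-irH^0}\|\le C\sqrt\varepsilon|r|$. Hence $\vartheta(H)=\vartheta(H^0)+O(\sqrt\varepsilon)$ in norm.

Let $2\delta_0$ be the distance from the support of $\vartheta$ to $\mathbb R\setminus\mathcal E$. Choose a smooth real function $\hat\varphi$ with $\hat\varphi(\eta)=1/\eta$ for $|\eta|\ge\delta_0$. It belongs to every Sobolev space. So $\hat\varphi(\eta)=\int\varphi(r)e^{ir\eta}dr$, with $\int(1+|r|)|\varphi|<\infty$ and $\overline{\varphi(-r)}=\varphi(r)$.

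The Fourier transform of the function $r\mapsto e^{irH^0}\bar P\vartheta(H)e^{-irH}$ is supported in $\{|\eta|\ge2\delta_0\}$. It is therefore recovered from its derivative by integration against $\varphi$, as in [5]:
$$
\bar P\vartheta(H)=-\sqrt\varepsilon\int\varphi(r)\,e^{irH^0}\bar PWe^{-irH}\,dr\;\vartheta(H).
$$
In particular $\bar P\vartheta(H)=O(\sqrt\varepsilon)$. Replace $e^{-irH}$ by $e^{-irH^0}$ on the right side, and use this bound once more. We get
$$
\bar P\vartheta(H)=-\sqrt\varepsilon\int\varphi(r)\,\bar PW[r]P\,dr\;\vartheta(H)+O(\varepsilon).
$$
Consequently $Y(s)=Pe^{-isH}\vartheta(H)$ satisfies
$$
iY'=(PHP+\varepsilon K)Y+O(\varepsilon^{3/2}),\qquad K=-\int\varphi(r)\,PW\bar PW[r]P\,dr. \tag{B.1}
$$
The error has its range in that of $P$, so its bound in norm also holds in $L^2(\tau)$.

### B.2. Averaging of the correction

By von Neumann's ergodic theorem, $K_L=L^{-1}\int_0^LK[r]\,dr$ converges in $L^2(\tau)$. The limit $\varsigma$ is bounded and commutes with $H^0$.

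We claim that $\varsigma$ is deterministic. Take an orthonormal basis of functions of one variable $g_y$ that contains the constant $1$, and form the product basis of functions of all the $g_y$. A nonconstant element $\pi$ of this basis has orthonormal translates. Covariance and Bessel's inequality give
$$
\|\mathbb E(\bar\pi\varsigma)\|_{\rm HS}\le\|\varsigma\|_2 .
$$
Thus $\mathbb E(\bar\pi\varsigma)$ is compact and commutes with $H^0$. By Lemma 3.1(b), $H^0$ has no eigenvalues, so this operator is zero. Hence $\varsigma=\mathbb E\varsigma=\Pi\mathbb EK$.

The function $\varsigma$ is real. Indeed, the complex conjugate of $\Pi\mathbb E(PW\bar PW[r]P)$ is the same expression at $-r$, and $\overline{\varphi(-r)}=\varphi(r)$.

Let $\tilde H=PHP+\varepsilon\varsigma$. By (B.1),
$$
e^{is\tilde H}Y(s)-Y(0)=-i\varepsilon\int_0^se^{is'\tilde H}(K-\varsigma)Y(s')\,ds'+O(\varepsilon^{3/2}|s|).
$$
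For $|s|\le t_*/\varepsilon$, the part $K_L-\varsigma$ contributes at most $t_*\|K_L-\varsigma\|_2$.

For the other part, write $K-K_L=i[H^0,B_L]$, with the bounded operator $B_L=-L^{-1}\int_0^L\int_0^rK[r']\,dr'dr$. Then
$$
\frac d{ds}\big(e^{is\tilde H}B_LY(s)\big)=e^{is\tilde H}(K-K_L)Y(s)+O_L(\sqrt\varepsilon).
$$
So this part contributes $O_L(\sqrt\varepsilon)$. Letting $\varepsilon\to0$ and then $L\to\infty$, we obtain
$$
\sup_{|s|\le t_*/\varepsilon}\big\|Pe^{-isH}\vartheta(H)-e^{-is\tilde H}P\vartheta(H)\big\|_2\to0 .
$$
Multiply by $P_0$ on the right, and use $\bar P\vartheta(H)=O(\sqrt\varepsilon)$ and $\|(\vartheta(H)-1)P_0\|_2=O(\sqrt\varepsilon)$. This gives $\|(e^{-isH}-e^{-is\tilde H})P_0\|_2\to0$, uniformly for $|s|\le t_*/\varepsilon$. In the interaction picture, this is Lemma 5.1. ∎
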